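\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}
\title{Sharp Exponential Segregation in the Schelling Model\\ for Every Tolerance Between $1/4$ and $1/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We analyze Schelling segregation on grids of dimension at least two, for every tolerance $\tau<1/2$. If $\tau>1/4$, a typical individual ends in a monochromatic region of radius $e^{(\gamma+o(1))m}$, where $m$ is the size of a neighborhood and $\gamma>0$ is given by a variational formula. The rescaled final configuration converges to a randomly colored Poisson--Voronoi tessellation. If $\tau\le 1/4$, almost nobody moves. Exponentially large monochromatic regions were previously known in the plane for $\tau>0.433$, with different exponents in the upper and lower bounds.
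\end{abstract}

\section{Introduction}

Schelling~\cite{Sch} observed that a city can become segregated even if none of its residents wants it to. In his model, individuals of two colors live on a grid, and an individual leaves when the fraction of like individuals nearby falls below a tolerance $\tau$. Simulations produce large monochromatic regions even for $\tau<1/2$, when everybody is content to be in a local minority. This paper determines for which $\tau<1/2$ such regions form, how large they are, and how they are arranged. We study the open version of the model, in which a departing individual is replaced by one of the other color, and we let the radius $w$ of the neighborhoods tend to infinity.

Rigorous work on Schelling's unperturbed dynamics began in one dimension~\cite{BIKK,BELP1}. In dimensions two and three, Barmpalias, Elwes and Lewis-Pye~\cite{BELP2} showed that almost nobody moves when $\tau<1/4$. Immorlica, Kleinberg, Lucier and Zadimoghaddam~\cite{IKLZ} were the first to prove exponential segregation in the plane. For $\tau=(1-\epsilon)/2$ with $\epsilon$ small, they showed that the monochromatic region of a given node has expected radius $e^{\Theta(\epsilon^2w^2)}$.

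Omidvar and Franceschetti strengthened this in three papers. In~\cite{OF1} they extended the bound in expectation to $\tau>0.433$, and obtained \emph{almost} monochromatic regions, again in expectation, for $\tau>0.344$. They then proved bounds that hold with high probability, first for $\tau>0.488$~\cite{OF2} and then for $\tau>0.433$~\cite{OF3}. To our knowledge these are the best previous results. Their upper and lower exponents differ, and they do not reach the interval $(1/4,0.344)$.

The same process is known in probability as the threshold voter model with threshold $1-\tau$. In 1993, Durrett and Steif~\cite{DS} proved that it fixates and gave results in support of the following picture for large neighborhoods in dimension $d\ge2$. Most sites never flip if $\tau<1/4$, whereas for $1/4<\tau<1/2$ the final state consists mostly of large monochromatic regions.

We prove that this picture is correct, in every dimension $d\ge2$ and for every symmetric convex neighborhood. For each $\tau\in(1/4,1/2)$ we find the exact exponential order of the region containing a given node, both with high probability and in expectation. We also identify the scaling limit of the final configuration, and we show that the endpoint $\tau=1/4$ belongs to the static phase. Our exponent is the value of a variational problem, which we do not solve in closed form. We do not treat $\tau=1/2$, where the mechanism is different; see~\cite{HS}.

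The answer involves two length scales. Rare initial fluctuations start droplets, which grow until they divide the grid into Voronoi cells. Other fluctuations produce small islands that resist the droplet passing over them. The size of a monochromatic region is set by the spacing of the islands. One consequence is that in the plane the exponent tends to zero at \emph{both} ends of $(1/4,1/2)$. As individuals become more tolerant the regions first grow, as in the earlier work, and eventually shrink again, although the Voronoi cells remain exponentially large.

There are two main obstacles. First, the droplet that reaches a given node is generated by whichever fluctuation happens to be nearby, and not by a seed of our design. We must therefore show that \emph{every} cascade either stops quickly or builds a large solid ball. We do this by counting adjacent pairs of flipped nodes in two different orders. Second, threshold growth is not additive, so two droplets of one color might together outrun a nearer droplet of the other color. We compute the speed of a front in each direction, and use a theorem from convex geometry to show that such cooperation gains nothing to first order.

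Section~\ref{sec:model} defines the model and states the results, and Section~\ref{sec:strategy} outlines the proof. Sections~\ref{sec:viral} and~\ref{sec:fronts} deal with the two obstacles, and Section~\ref{sec:main} combines them.

\subsection{Other Related Work}

Viral nodes and the permanence of large balls come from~\cite{IKLZ}, although our definition of a viral node is different. Stable sets are used in~\cite{BELP2}. The idea of a race won by the nearest seed in a suitable norm is from~\cite{OF2,OF3}.

Gravner and Griffeath studied limit shapes of threshold growth~\cite{GG1} and obtained Poisson--Voronoi limits for deterministic automata with many colors~\cite{GG2}. Bohman~\cite{Boh} proved that deterministic threshold growth with a square neighborhood in $\Z^2$ either stops or fills the plane, and Bohman and Gravner~\cite{BG} proved that a large occupied set lies near every occupied site. Our Lemma~\ref{lem:erosion} is an analogue of these results for large neighborhoods that tolerates noise in the environment. The number of adjacent pairs is the usual energy for threshold dynamics, and comparison with barriers is a standard tool for fronts.

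\section{Model}\label{sec:model}

Fix $d\ge2$ and a convex body $B\subseteq[-1,1]^d$ with $B=-B$. The nodes form the torus $(\Z/n\Z)^d$. The \emph{neighborhood} of $x$ is $N(x)=x+(wB\cap\Z^d)$, and $m=|N(x)|$. The model of~\cite{IKLZ,OF3} is the case $B=[-1,1]^2$. Distances are in $\ell_\infty$ unless we say otherwise, and $N_r(x)$ is the cube of radius $r$ about $x$.

In the initial configuration $\sigma_0$, the nodes are independently positive or negative with equal probability. Fix $\tau<1/2$ and put $\alpha=1/2-\tau$. A node $x$, of either sign, is \emph{positively biased} if fewer than $\tau m$ nodes of $N(x)$ are negative. Negative bias is defined symmetrically, as are all signed notions below. Each node has a Poisson clock of rate one, and a biased node takes the sign of its bias when its clock rings. Every flip lowers the number of disagreeing pairs of neighbors, so the process reaches a final configuration $\sigma_T$. Let $r_T(x)$ be the largest radius of a cube that contains $x$ and is monochromatic in $\sigma_T$.

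We now define the exponent. Write $\av f(z)$ for the average of $f$ over $z+B$. A \emph{profile} is a measurable $\rho:\R^d\to[0,1]$ that equals $1/2$ outside a bounded set. It represents the initial density of positive nodes on the scale $w$. Put $\rho_0=\rho$, and let $\rho_{j+1}$ equal $1$ where $\av{\rho_j}>1-\tau$ and $\rho_j$ elsewhere. Let $\bar\rho=\lim_j\rho_j$. Call $\rho$ \emph{persistent} if there is a nonempty compact set $S$ with $\av{\bar\rho\one_S}>\tau$ on $S$. With $H(s)=s\log(2s)+(1-s)\log(2-2s)$, define
\[
I(\rho)=\frac1{\vol B}\int H(\rho(z))\,dz,\qquad
\gamma=\frac1d\inf\{I(\rho):\rho\text{ is persistent}\}.
\]

\begin{theorem}\label{thm:main}
Let $1/4<\tau<1/2$. Then $0<\gamma<\infty$, and there is a constant $c_0$ such that, as $w\to\infty$ with $n\ge10e^{c_0m}$,
\[
\frac{\log r_T(x)}m\to\gamma\ \text{ in probability},\qquad\frac{\log\E[r_T(x)]}m\to\gamma .
\]
\end{theorem}

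For the scaling limit, let $Z$ be uniform in $B$ and put
\[
g(\theta)=\E\, e^{-|\theta\cdot Z|},\qquad P=\{\theta\in\R^d:g(\theta)\ge4\tau-1\},\qquad\|v\|_*=\max_{\theta\in P}\theta\cdot v .
\]

\begin{theorem}\label{thm:voronoi}
In the setting of Theorem~\ref{thm:main} there is a length $L$, with $e^{H(1-\tau)m/d-o(m)}\le L\le e^{O(m)}$, for which the field $z\mapsto\sigma_T(\lfloor Lz\rfloor)$ converges in finite-dimensional distributions. In the limit, $z$ has the sign of the $\|\cdot\|_*$-nearest point of a unit Poisson process on $\R^d$ whose points carry independent uniform signs.
\end{theorem}

\begin{theorem}\label{thm:static}
Let $\tau\le1/4$. As $w\to\infty$ with $n\ge w^{d+3}$, the probability that a given node ever flips tends to zero.
\end{theorem}

\begin{proposition}\label{prop:values}
For $1/4<\tau<1/2$ we have $\min\{H(1-\tau),H(2\tau)/2\}\le d\gamma<\infty$. If $\alpha<2^{-d-1}$ then $d\gamma\le(1+(2\alpha)^{1/d})^dH(1-\tau)$. If $d=2$ then $\gamma=O(\tau-1/4)$ as $\tau\downarrow1/4$.
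\end{proposition}

For $B=[-1,1]^2$ and $\tau=(1-\epsilon)/2$ with $\epsilon$ small, this gives $\gamma m=(1+O(\sqrt\epsilon)+o(1))\epsilon^2w^2$. Proposition~\ref{prop:values} and Theorem~\ref{thm:static} are proved in Appendices~\ref{app:values} and~\ref{app:static}. The proofs are local, so all three theorems also hold on $\Z^d$, with $\sigma_T$ the pointwise limit of the process (compare~\cite{DS}).

\section{Proof Strategy}\label{sec:strategy}

Until Appendix~\ref{app:static} we assume $1/4<\tau<1/2$. The proof has four steps.

\medskip\noindent\textbf{1.} The initial configuration and the clocks look uniform, apart from sparse defects. A cascade that starts at a defect either stays within distance $O(w)$ of it or builds a large ball. In the second case we speak of a viral node (Lemmas~\ref{lem:erosion} and~\ref{lem:viral}).

\medskip\noindent\textbf{2.} Negative bias spreads from the negatively viral nodes at speed at most $(1+o(1))w$ in the norm $\|\cdot\|_*$. A positive ball that is not obstructed travels at speed at least $(1-o(1))w$ (Lemmas~\ref{lem:limit} and~\ref{lem:fast}).

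\medskip\noindent\textbf{3.} Viral nodes are asymptotically Poisson. The one nearest to $x$ therefore has a macroscopic lead, and it converts a large region around $x$, except near defects (Lemma~\ref{lem:race}).

\medskip\noindent\textbf{4.} The other color survives near a defect only if it can form a stable island there. Such islands have density $e^{-(d\gamma+o(1))m}$ (Lemma~\ref{lem:ldp}), and their spacing determines $r_T(x)$.

\medskip
Throughout, $w$ is large, $R=w^2$ and $u=w^{d+1}$. The letter $c$ denotes positive constants that depend only on $\tau,d,B$. We will choose small constants $\eta,\varepsilon,\delta$ and a large constant $k$, in that order. Constants in $O(\cdot)$ may depend on these too.

\section{Viral Nodes}\label{sec:viral}

The \emph{positive closure in} a set $\Gamma$ is obtained from $\sigma_0$ by repeatedly flipping positively biased negative nodes of $\Gamma$ until none is left. It does not depend on the order of the flips, and it increases with $\sigma_0$ and with $\Gamma$. Induction over the flips gives the following principle, for the actual process or any other sequence of permitted flips.
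\begin{quote}
\emph{Domination.} Suppose that, up to some time, every node of $\Gamma$ that flips to positive has its neighborhood inside $\Gamma$. Then every node of $\Gamma$ that is positive at that time is positive in the positive closure in $\Gamma$.
\end{quote}
A set $S$ is \emph{stable} if $|N(y)\cap S|\ge\tau m$ for all $y\in S$. Once a stable set is monochromatic, it stays so.

\begin{definition}
A node $y$ is \emph{positively viral} if the positive closure in $N_R(y)$ is positive on some Euclidean ball of radius $w^{3/2}$ inside $N_R(y)$. It is a \emph{positive $C$-island} if the positive closure in $N_{Cw}(y)$ is positive on some nonempty stable subset of $N_{Cw}(y)$. These are increasing events, and we write $p$ and $q_C$ for their probabilities.
\end{definition}

Partition the grid into cubic \emph{cells} of side $\ell=\lceil\delta w\rceil$. A cell $Q$ is \emph{balanced} if it initially has $(1/2\pm\delta)|Q|$ nodes of each sign. Each neighborhood is a union of cells up to $c\delta m$ nodes, and $|N(y)\setminus N(z)|\le cm\|y-z\|_\infty/w$. We use these two facts freely.

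\begin{lemma}\label{lem:ball}
There is $K\ge1$ such that the following hold for all small $\delta$. Write $D(y)$ for the Euclidean ball of radius $Kw$ about $y$.
\begin{enumerate}
\item[(a)] Every Euclidean ball of radius at least $Kw$ is stable.
\item[(b)] Suppose that the cells meeting $N_{(K+2)w}(y)$ are balanced. Consider a configuration in which $D(y)$ and all initially positive nodes of this cube are positive. If $y'$ is one lattice step from $y$, then every node of $D(y')$ is positively biased.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\kappa=\min\{\alpha,\tau-1/4\}$. Let $z$ be in a ball of radius at least $Kw$, or within Euclidean distance $1$ of it. The ball contains the part of $N(z)$ on one side of a hyperplane that passes within $c(w/K+1)$ of $z$. Since $N(z)$ is symmetric about $z$, the ball contains at least $(1/2-\kappa)m$ nodes of $N(z)$ when $K$ is large. This proves (a). In (b), $N(z)$ has at most $(1/4+\kappa/2+c\delta)m<\tau m$ negative nodes.
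\end{proof}

Choose $c_0$ so that $2^{-|D(y)|-1}\ge e^{-c_0m}$, and put $W=e^{c_0m}$. We work in the window $N_{3W}(x)$, regarded as a subset of $\Z^d$, and consider only its cells. Extend the clocks to negative times. A cell $Q$ is \emph{regular at time $t$} if, for each sign and each $s\in[0,1/\delta]$, it has $(e^{-s}/2\pm\delta)|Q|$ nodes of that initial sign whose clocks are silent during $(t-s,t]$. An unbalanced cell is never regular.

\begin{lemma}\label{lem:typical}
For every $\delta$ there is $k$ such that the following hold with probability at least $1-e^{-c_0m}/2$.
\begin{enumerate}
\item[(T1)] For every $y$ and every $|t|\le W$, at most $k$ cells meeting $N_{u^7}(y)$ are irregular at some time in $[t-u^7,t+u^7]$.
\item[(T2)] Every clock in the window rings in every subinterval of $[0,W]$ of length $u$.
\end{enumerate}
\end{lemma}
\begin{proof}
The counts in the definition of regularity are monotone in the time interval. Round its endpoints to multiples of $\delta/10$ and apply Hoeffding's inequality. This shows that a given cell is irregular somewhere in a given period of length $3u^7$ with probability at most $e^{-c'm}$, where $c'=c'(\delta)>0$. Different cells are independent, and there are at most $e^{cm}$ choices of $y$ and of an integer $t$. A union bound gives (T1) for large $k$. Property (T2) fails with probability at most $e^{cm-u/2}$.
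\end{proof}

We call the environment \emph{typical} if (T1) and (T2) hold. A node is \emph{$a$-clear} if its distance from every unbalanced cell exceeds $aw$. An \emph{$a$-cluster} is a connected component of the nodes that are not $a$-clear. In a typical environment, clusters have diameter $O(w)$. If a node is not $a$-clear, its neighborhood lies in a single $(a+1)$-cluster.

By Lemma~\ref{lem:ball}(b), a positive ball $D(y)$ can \emph{slide} along any lattice path of $(K+3)$-clear nodes, leaving positive balls behind it. This is possible in a closure in any set containing the balls. It also happens in the actual process, in time at most $u$ per step, as long as no node within $(K+2)w$ of the path has flipped to negative. The next lemma supplies paths.

\begin{lemma}\label{lem:path}
For $a\ge1$ put $a^*=4(dk+1)a$. In a typical environment, any two $a^*$-clear nodes $y,y'$ at distance at most $u^6$ are joined by a lattice path of $a$-clear nodes. The path has length $O(\|y-y'\|_\infty+w)$ and stays within $O(w)$ of the box spanned by $y$ and $y'$.
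\end{lemma}
\begin{proof}
Join $y$ to $y'$ by $d$ segments parallel to the axes, and translate this path by $iv$ for $0\le i\le dk$, where $v=\lceil3aw\rceil(1,\dots,1)$. As $d\ge2$, a cell is within $aw$ of at most one translate of each segment. By (T1), some translate of the whole path is $a$-clear. Its ends can be joined to $y$ and $y'$ inside cubes of $a$-clear nodes.
\end{proof}

We come to the key lemma. It says that a cascade cannot pass through a balanced region without building a ball.

\begin{lemma}\label{lem:erosion}
There is $C_0$ such that the following holds for all small $\delta$. Suppose that $N_{C_0w}(y)\subseteq\Gamma$, that all cells meeting $N_{C_0w}(y)$ are balanced, and that $y$ is positively biased in the positive closure in $\Gamma$. Then this closure is positive on some ball $D(z)\subseteq N_{C_0w}(y)$.
\end{lemma}
\begin{proof}
Let $F$ be the set of nodes flipped by the closure. For a set $A$, write $\deg_A(v)=|N(v)\cap A|$, and let $e(A)$ be the number of pairs of distinct neighbors in $A$. We fix one large value of $c$ for this proof. We will choose $C_0$ so that all nodes considered, and their neighborhoods, lie in $N_{C_0w}(y)$. These neighborhoods start with $(1/2\pm c\delta)m$ negative nodes. Hence:
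\begin{enumerate}
\item[(i)] each $v\in F$ has at least $(\alpha-c\delta)m$ neighbors that flipped before it, and $\deg_F(y)\ge(\alpha-c\delta)m$;
\item[(ii)] each node $b$ that is negative in the closure has $\deg_F(b)\le(\alpha+c\delta)m$.
\end{enumerate}
Put $l=\lceil16cK/\alpha\rceil+1$ and $\beta=(\alpha/2)^l/13$, and assume $c\delta\le\beta$.

\emph{Counting in the order of the flips.} The quantity $|F\cap N_{jw}(y)|$ is at least $\alpha m/2$ for $j=1$ and at most $cj^dm$ for all $j$. So there is $j_0$, bounded in terms of $\beta$ and $c$, at which increasing $j$ by one multiplies it by at most $1+\beta$. Let $A=F\cap N_{j_0w}(y)$, and take $C_0$ to exceed the bound on $j_0$ by $K+5$. At most $\beta m|A|$ pairs of neighbors join $A$ to $F\setminus A$, so (i) gives
\begin{equation}\label{eq:dense}
e(A)\ge(\alpha-2\beta)m|A|.
\end{equation}

\emph{Counting in the order of depth.} The \emph{depth} of $v$ is the $\ell_\infty$ distance, in the grid of cells, from the cell of $v$ to the nearest cell containing a node that is negative in the closure. If some $v\in A$ has depth greater than $J=\lceil K/\delta\rceil$, then $D(v)$ is positive and we are done. Suppose not, and let $A_j$ be the set of nodes of $A$ of depth at least $j$. We claim that, for $i\ge0$,
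\begin{equation}\label{eq:shift}
\deg_{A_j}(v)\le(\alpha+c(i+1)\delta)m\qquad\text{if $v\in A_j$ has depth at most $j+i$.}
\end{equation}
Take a negative node $b$ whose cell has offset $h\in\Z^d$ from the cell of $v$, with $\|h\|_\infty\le\min\{j+i,J\}$. If $j=0$, then $v$ is within $(i+1)\ell$ of $b$, and \eqref{eq:shift} follows from (ii). If $j\ge1$, choose $h'\in\Z^d$ with $\|h'\|_\infty\le j-1$ and $\|h-h'\|_\infty\le i+1$. When a cell $Q$ meets $A_j$, the cell $Q+\ell h'$ is entirely positive in the closure. Since both cells are balanced,
\[
|A_j\cap Q|\le|F\cap(Q+\ell h')|+2\delta|Q|.
\]
Summing over the cells in $N(v)$ bounds $\deg_{A_j}(v)$ by $\deg_F(v+\ell h')$ plus a constant multiple of $\delta m$. The node $v+\ell h'$ is within $(i+2)\ell$ of $b$, so (ii) again gives \eqref{eq:shift}.

Remove the layers $A_0\setminus A_1,A_1\setminus A_2,\dots$ in turn. By \eqref{eq:shift} with $i=0$, we have $e(A)-e(A_j)\le(\alpha+\beta)m|A\setminus A_j|$. Together with \eqref{eq:dense}, this gives
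\[
e(A_j)\ge\alpha m|A_j|-3\beta m|A|.
\]
On the other hand, \eqref{eq:shift} with $i=\lfloor\alpha/(4c\delta)\rfloor$ gives
\[
2e(A_j)\le\tfrac32\alpha m|A_j|+m|A_{j+i}|.
\]
Therefore $|A_{j+i}|\ge(\alpha/2)|A_j|-6\beta|A|$. Iterating, $|A_{li}|\ge((\alpha/2)^l-12\beta)|A|>0$. But $li\ge l\alpha/(8c\delta)>2K/\delta\ge J$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:viral}
Put $a_1=(K+3)^*+C_0$.
\begin{enumerate}
\item[(a)] In a typical environment, an $a_1$-clear node $y\in N_{2W}(x)$ that is positively biased in the positive closure in $N_R(y)$ is positively viral.
\item[(b)] $e^{-c_0m}\le p\le(2R+1)^de^{-H(1-\tau)m}$.
\item[(c)] There is a constant $C$ with $p\le2(2R+1)^dq_C$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Lemma~\ref{lem:erosion} gives a positive ball $D(z)$ with $z$ a $(K+3)^*$-clear node. By (T1), $N_{R/2}(y)$ contains a cube of radius $w^{3/2}$ all of whose nodes are $(K+3)^*$-clear. Using Lemma~\ref{lem:path}, slide the ball to each node of that cube.

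(b) If $x$ is viral, some node of $N_R(x)$ is biased in $\sigma_0$. The upper bound follows from Chernoff's inequality. With probability at least $1/2$, all cells meeting $N_{2R}(x)$ are balanced. If we make $D(x)$ positive in such a configuration, sliding shows that $x$ becomes viral. The configurations obtained in this way have total probability at least $2^{-|D(x)|-1}$.

(c) Suppose that $x$ is positively viral and the environment is typical. The ball of radius $w^{3/2}$ contains an $a_1$-clear node that was initially negative. Let $y$ be the first $a_1$-clear node flipped by the closure in $N_R(x)$. It has a neighbor that flipped earlier, so $N(y)$ lies in an $(a_1+2)$-cluster $\Gamma$. By domination, $y$ is positively biased in the closure in $\Gamma$. Choose $C\ge C_0$ so that $Cw$ bounds the diameter of $\Gamma$. By Lemmas~\ref{lem:erosion} and~\ref{lem:ball}(a), $y$ is a $C$-island. Thus $p\le(2R+1)^dq_C+e^{-c_0m}/2$, and we apply (b).
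\end{proof}

Closures ignore flips of the opposite sign. The next lemma, proved in Appendix~\ref{app:realize}, shows that they are nevertheless realized by the process.

\begin{lemma}\label{lem:realize}
For each $y$ there is an event $G_y^+$, determined by the spins and clocks in $N_{2u^5}(y)$, with two properties. On $G_y^+$, every node of $N_R(y)$ that is positive in the positive closure in $N_R(y)$ is positive at time $u^3$. Moreover, $\Pr[G_y^+\mid E]\ge1-e^{-cm}$ for every nonempty increasing event $E$ of $\sigma_0$.
\end{lemma}

\section{Front Propagation}\label{sec:fronts}

We use Busemann's theorem for log-concave measures~\cite{KYZ}, \cite[Theorem 3.3]{CFPP}: if $f$ is an even log-concave probability density, then $v\mapsto\|v\|_2/\int_{v^\perp}f$ is a norm. Apply it on $\R^{d+1}$ with $f(z,s)$ proportional to $\one_B(z)e^{-|s|}$. The norm of $(\theta,-1)$ is then a constant multiple of $1/g(\theta)$. Hence $1/g$ is convex, and \emph{$P$ is convex}.

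The function $g$ is continuous, and it decreases strictly from $1$ to $0$ along each ray. So $P$ is a symmetric convex body and $\|\cdot\|_*$ is a norm. For $0<\varepsilon<1/2$ there is $\kappa_\varepsilon>0$ such that
\begin{equation}\label{eq:slack}
g\ge4\tau-1+\kappa_\varepsilon\ \text{ on }(1-\varepsilon)P,\qquad
g\le4\tau-1-\kappa_\varepsilon\ \text{ off the interior of }(1+\varepsilon)P .
\end{equation}
From now on $\delta$ is small in terms of $\kappa_\varepsilon$, and the environment is typical.

The following count explains the definition of $g$. Let $\theta\in2P$, and suppose that the cells meeting $N(y)$ are regular at time $t$. For $z\in N(y)$, let $s_z\ge0$ be within $\delta$ of $(\theta\cdot(y-z)/w)_+$. On each cell, $s_z$ is constant up to $c\delta$. Summing over cells and using the symmetry of $Z$, we find that for either sign
\begin{equation}\label{eq:count}
\#\{z\in N(y)\text{ of that initial sign, silent during }(t-s_z,t]\}=\Big(\frac{1+g(\theta)}4\pm c\delta\Big)m .
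\end{equation}
The main term equals $\tau m$ exactly when $\theta$ is on the boundary of $P$.

\begin{lemma}\label{lem:limit}
Let $V$ consist of the negatively viral nodes and all points outside $N_W(x)$. No $a_1$-clear node $y$ is negatively biased at a time $t<(1-\varepsilon)\dist_*(y,V)/w-w^2$.
\end{lemma}
\begin{proof}
We construct a lower bound $\psi$ for the time at which negative bias appears.

\emph{A smooth barrier.} Let $f=(1-\varepsilon)\dist_*(\cdot,V)/w$. Since $P$ is convex, $w\nabla f\in(1-\varepsilon)P$ almost everywhere. Convolve $f$ with a smooth probability density at scale $w^2$, subtract $w^2/2$, and call the result $\phi$. Then $\phi=f-w^2/2+O(w)$, the second derivatives of $\phi$ are $O(w^{-3})$, and convexity gives $w\nabla\phi\in(1-\varepsilon)P$ everywhere.

\emph{Flattening at defects.} Call a cell \emph{defective} if it is irregular at some time within $w$ of the value of $\phi$ at its center. Unbalanced cells are defective. By (T1), at most $k$ defective cells meet any cube of radius $u^7$. A \emph{zone} is a connected component of the set of nodes within $(a_1+2)w$ of defective cells. Zones have diameter $O(w)$.

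For a defective cell $Q$, let $J_Q$ be the smallest interval containing the values of $\phi$ on its zone. This interval has length $O(1)$. Let $\chi_Q$ be a $w^{-2}$-Lipschitz function into $[0,1]$ that equals $1$ within distance $w^2$ of $Q$ and vanishes beyond distance $2w^2$. Put
\[
\Phi_z(s)=s-\int_{-\infty}^s\max_Q\chi_Q(z)\one_{J_Q}(s')\,ds',
\]
where an empty maximum is zero. Each $\Phi_z$ is nondecreasing and $1$-Lipschitz. Also $s-O(1)\le\Phi_z(s)\le s$, and $|\Phi_z-\Phi_{z'}|=O(\|z-z'\|_\infty/w^2)$. For $z$ in the zone of $Q$, the function $\Phi_z$ is constant on $J_Q$. Hence $z\mapsto\Phi_z(\phi(z))$ varies by $O(1/w)$ on each zone. Replace it on each zone by its minimum there, and call the result $\psi$. Then $\psi$ is constant on zones, $\phi-O(1)\le\psi\le\phi$, and
\begin{equation}\label{eq:psi}
\psi(y)-\psi(z)\le(\theta\cdot(y-z)/w)_++O(1/w)\qquad\text{for }z\in N(y),\quad\theta=w\nabla\phi(y).
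\end{equation}
In particular $\psi\ge f-w^2$ everywhere, and $\psi<0$ on $V$.

\emph{The first violation.} Suppose that an $a_1$-clear node $y$ is negatively biased at a time $0\le t<\psi(y)$, and take $t$ minimal. Then $y\notin V$. Up to time $t$, an $a_1$-clear node $z$ can flip to negative only after time $\psi(z)$.

Suppose first that $y$ is within $(a_1+1)w$ of a defective cell, so that $N(y)$ lies in a zone $\Gamma$. Since $\psi>t$ on $\Gamma$, the nodes of $\Gamma$ that have flipped to negative are not $a_1$-clear. Their neighborhoods therefore lie in $\Gamma$. By domination, $y$ is negatively biased in the negative closure in $\Gamma\subseteq N_R(y)$. Lemma~\ref{lem:viral}(a) gives $y\in V$, a contradiction.

Otherwise all nodes of $N(y)$ are $a_1$-clear, and the cells meeting $N(y)$ are regular at time $\psi(y)$. An initially positive $z\in N(y)$ is still positive at time $t$ if it is silent during $(\psi(z),\psi(y)]$. By \eqref{eq:psi}, \eqref{eq:count} and \eqref{eq:slack}, there are at least $(\tau+\kappa_\varepsilon/4-c\delta)m\ge\tau m$ such nodes. So $y$ is not negatively biased, again a contradiction.
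\end{proof}

We next prove the matching lower bound on the speed, away from defects.

\begin{lemma}\label{lem:fast}
Let $y\in N_W(x)$, and suppose that $D(y)$ is positive at a time $t_0\le W-u^3$. Suppose that the cells meeting $N_{wu^3}(y)$ are regular throughout $[t_0,t_0+u^3]$, and that no $a_1$-clear node of this cube is negatively biased up to time $t_0+u^3$. If $\|y'-y\|_*\le2u^3$, then $D(y')$ is positive by time $t_0+(1+2\varepsilon)\|y'-y\|_*/w+O(u^2)$.
\end{lemma}
\begin{proof}
We consider only nodes within $O(u^3)$ of $y$. They are $a_1$-clear, so none of them flips to negative up to time $t_0+u^3$. By sliding, $N_{2R}(y)$ is positive at time $t_1=t_0+u^2$.

Choose a norm $\nu$, smooth away from the origin, with $(1+\varepsilon)\|\cdot\|_*\le\nu\le(1+2\varepsilon)\|\cdot\|_*$. Put $\psi(z)=t_1+\nu(z-y)/w$. We claim that every $z$ with $\nu(z-y)\le5u^3$ is positively biased at time $\psi(z)$, and hence until time $t_0+u^3$. Given the claim, (T2) completes the proof.

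The claim is clear for $z\in N_R(y)$. For other $z$ we use induction in order of $\psi(z)$. Let $\theta=\nabla\nu(z-y)$, which lies in $(1+2\varepsilon)P$. Since $\theta\cdot(z-y)=\nu(z-y)\ge(1+\varepsilon)\|z-y\|_*$, the vector $\theta$ is not in the interior of $(1+\varepsilon)P$. For $z'\in N(z)$ we have, uniformly,
\[
\psi(z)-\psi(z')=\theta\cdot(z-z')/w+o(1).
\]
By induction, a node $z'\in N(z)$ that is negative at time $\psi(z)$ was initially negative and silent during $(\psi(z'),\psi(z)]$. By \eqref{eq:count} and \eqref{eq:slack}, there are fewer than $\tau m$ such nodes.
\end{proof}

We can now decide the race. Given $0<\eta<1$, take $\varepsilon=\eta^2/100$, choose $\delta$ and $k$ accordingly, and put $a_2=(a_1+K+3)^*$.

\begin{lemma}\label{lem:race}
Let $e^{cm}\le L\le W/w$. Suppose that $y$ is positively viral, that $G_y^+$ holds, and that $\|y-x\|_*\le L/\eta$. Suppose that every negatively viral node is at $\|\cdot\|_*$-distance at least $\|y-x\|_*+\eta L$ from $x$. Then every $a_2$-clear node $x'$ with $\|x'-x\|_*\le\eta L/4$ is positive in $\sigma_T$ and never flips to negative.
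\end{lemma}
\begin{proof}
For $z$ on the segment from $y$ to $x'$, the triangle inequality gives $\dist_*(z,V)\ge\|z-y\|_*+\eta L/2$. Also $\|z-y\|_*\le2L/\eta$. By Lemma~\ref{lem:limit} and the choice of $\varepsilon$, no $a_1$-clear node within distance $u^4$ of $z$ is negatively biased before time
\begin{equation}\label{eq:deadline}
(1+3\varepsilon)\|z-y\|_*/w+\eta L/(4w).
\end{equation}

Mark points $y=z_0,z_1,\dots,z_J=x'$ on the segment, at $\|\cdot\|_*$-spacing $u^3$ except for a shorter last step. Choose $a_2$-clear nodes $y_i$ within distance $R$ of $z_i$, with $y_J=x'$. Since $y$ is viral and $G_y^+$ holds, we can arrange that $D(y_0)$ is positive at time $u^3$.

We move the ball from each $y_i$ to $y_{i+1}$. Before the deadline \eqref{eq:deadline}, a step can always be made in time $O(u^4)$, by sliding along a path from Lemma~\ref{lem:path} with $a=a_1+K+3$. When the regularity hypothesis of Lemma~\ref{lem:fast} holds, the step takes time at most $(1+2\varepsilon+o(1))u^3/w$.

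Any $u^2$ consecutive steps take place within distance $O(u^5)$ and time $O(u^6)$. By (T1) they encounter at most $k$ irregular cells, and each of these spoils $O(w)$ steps. The spoiled steps take total time $O(wu^4)=o(u^5/w)$. By induction on $i$, the ball $D(y_i)$ is positive by time $(1+3\varepsilon)\|z_i-y\|_*/w+O(u^6)$. This precedes \eqref{eq:deadline} by an exponentially large margin, which justifies the next step.

So $D(x')$ becomes positive before $x'$ is ever negatively biased. It remains positive because it is stable.
\end{proof}

\section{Completing the Proof of Theorems~\ref{thm:main} and~\ref{thm:voronoi}}\label{sec:main}

The last ingredient is the density of islands, which we compute in Appendix~\ref{app:ldp}.

\begin{lemma}\label{lem:ldp}
For every $C$ we have $\limsup_w m^{-1}\log q_C\le-d\gamma$. Moreover, $\sup_C\liminf_w m^{-1}\log q_C\ge-d\gamma$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:voronoi}]
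Partition the window into cubic tiles of side $u^3$. Mark a tile positively if it contains $N_{R+w}(y)$ for some positively viral $y$, and let $\pi$ be the probability of this event. Mark tiles negatively in the same way. Different tiles are independent. Packing a tile with disjoint cubes, and using a union bound in the other direction, gives
\[
c(u^3/R)^dp\le\pi\le u^{3d}p .
\]
By Harris's inequality, a tile has both marks with probability at most $\pi^2$. Put $L=u^3(2\pi)^{-1/d}$. The marked tiles, rescaled by $1/L$, converge to a unit Poisson process with independent uniform signs. Furthermore $(2p)^{-1/d}\le L\le cRp^{-1/d}$. Lemma~\ref{lem:viral}(b) now gives the stated bounds on $L$, and also $L\le W/w$.

Within distance $O(L)$ of $x$, the expected number of viral nodes is $O(L^dp)=O(R^d)$. Among these, the expected number whose cube $N_{R+w}(y)$ crosses a tile boundary is $O(R^{d+1}/u^3)=o(1)$. The expected number for which the event of Lemma~\ref{lem:realize} fails is $O(R^de^{-cm})=o(1)$.

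In the Poisson process, the nearest point to a given location is almost surely strictly nearer than all the others. So the hypotheses of Lemma~\ref{lem:race} hold, for the sign of the marked tile nearest to $x$, with probability at least $1-\omega(\eta)-o(1)$. Here $\omega(\eta)\to0$ as $\eta\to0$. The node $x$ is $a_2$-clear with probability $1-o(1)$, and then it ends with that sign. Apply this to finitely many nodes $\lfloor Lz\rfloor$, and let $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:values} gives $0<\gamma<\infty$.

\emph{Lower bound.} Fix $0<\beta<\gamma$ and put $r=e^{(\gamma-\beta)m}$. By Lemmas~\ref{lem:viral}(c) and~\ref{lem:ldp}, $L\ge(2p)^{-1/d}\ge e^{(\gamma-o(1))m}$, so $r=o(L)$. Suppose that the hypotheses of Lemma~\ref{lem:race} hold, say for the positive sign, and that $z\in N_r(x)$ is negative in $\sigma_T$. Then $z$ is not $a_2$-clear. Let $\Gamma$ be its $(a_2+1)$-cluster.

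By Lemma~\ref{lem:race}, the nodes of $\Gamma$ that flip to negative or end negative are not $a_2$-clear, so their neighborhoods lie in $\Gamma$. By domination, the nodes of $\Gamma$ that end negative are negative in the negative closure in $\Gamma$. They form a stable set, because none of them is positively biased in $\sigma_T$. Hence $z$ is a negative $C$-island, for a constant $C=C(\eta)$. We conclude that
\[
\Pr[N_r(x)\text{ is not monochromatic in }\sigma_T]\le\omega(\eta)+o(1)+2(2r+1)^dq_C .
\]
The last term tends to zero by Lemma~\ref{lem:ldp}. Letting $\eta\to0$ shows that $r_T(x)\ge r$ with probability tending to one. The lower bound on the expectation follows.

\emph{Upper bound.} Fix $C$. If $y$ is a positive $C$-island and $G_y^+$ holds, then $N_{Cw}(y)$ has a positive node in $\sigma_T$. This event has probability at least $q_C/2$ and is determined inside $N_{2u^5}(y)$. The same holds for the negative sign. If $r_T(x)\ge r$, one of the $2^d$ cubes of side $r$ with a corner at $x$ is monochromatic. Packing these cubes with disjoint translates of $N_{2u^5}(y)$ gives
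\[
\Pr[r_T(x)\ge r]\le2^{d+1}\exp\big(-\tfrac12q_C\lfloor r/(5u^5)\rfloor^d\big).
\]
Summing over $r$, we get $\E[r_T(x)]=O(u^5q_C^{-1/d})$. Since $C$ is arbitrary, Lemma~\ref{lem:ldp} gives $\E[r_T(x)]\le e^{(\gamma+o(1))m}$. Markov's inequality completes the proof.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:realize}}\label{app:realize}

Let $G_y^+$ be the intersection of three events.
\begin{enumerate}
\item No node of $N_{u^5}(y)$ is negatively biased in $\sigma_0$.
\item There is no sequence of $u^4$ rings, at increasing times in $[0,u^3]$, such that consecutive rings are at neighboring nodes and the last is in $N_{R+w}(y)$.
\item Every clock in $N_R(y)$ rings in each interval $(iu,(i+1)u]$ with $0\le i<u^2$.
\end{enumerate}
The first event is increasing and has probability at least $1-e^{-cm}$. By Harris's inequality, the same bound holds conditionally on $E$. The other two events are independent of $\sigma_0$. The expected number of sequences in the second is at most $|N_{R+w}(y)|(mu^3)^{u^4}/(u^4)!\le e^{-u}$, and the third fails with probability at most $e^{-u/2}$.

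A node can flip to negative only if it was negatively biased in $\sigma_0$ or a neighbor flipped to negative earlier. Tracing flips backward, we see that on $G_y^+$ no node of $N_{R+w}(y)$ flips to negative up to time $u^3$. List the flips of the closure in a permitted order. At the start of each interval in the third event, the first listed node that is still negative is positively biased, so it flips during that interval. The list has at most $(2R+1)^d\le u^2$ entries. \qed

\section{Proof of Lemma~\ref{lem:ldp}}\label{app:ldp}

Let $\Sigma=[-C-1,C+1]^d$. Rescale by $1/w$, and identify a configuration with the step function on $\Sigma$ that is $1$ at positive nodes and $0$ at negative nodes. The $[0,1]$-valued functions on $\Sigma$ form a compact metrizable space in the weak topology. In this space, $\sigma_0$ satisfies the large deviation principle with speed $m$ and rate $I$, where functions are extended by $1/2$ outside $\Sigma$. This is Cram\'er's theorem for block averages, followed by a projective limit~\cite{DZ}. If step functions converge weakly to $f$, their neighborhood averages converge to $\av f$ uniformly on $[-C,C]^d$, by equicontinuity.

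\medskip\noindent\emph{Lower bound.} Let $\rho$ be persistent, with witness $S$. By compactness, $\av{\rho_j\one_S}>\tau$ on $S$ for some finite $j$. Choose $C$ so that $(-C+1,C-1)^d$ contains $S$ and the support of $\rho_j-1/2$.

Consider configurations converging weakly to $\rho$ as $w\to\infty$. Along a subsequence, their closures in $N_{Cw}(0)$ converge to some $f\ge\rho$. On every compact subset of $\{\av f>1-\tau\}\cap(-C,C)^d$, these closures are eventually positive. Induction gives $f\ge\rho_j$ almost everywhere. By continuity, $\av{f\one_{S'}}>\tau$ on $S'$ for some finite union $S'$ of closed cubes that contains $S$. For large $w$, the nodes of $wS'$ that are positive in the closure then form a nonempty stable set.

It follows that there is a weak neighborhood of $\rho$ in which, for all large $w$, every configuration makes the origin a $C$-island. Hence $\liminf m^{-1}\log q_C\ge-I(\rho)$.

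\medskip\noindent\emph{Upper bound.} By compactness and the lower semicontinuity of $I$, it suffices to prove $I(\rho)\ge d\gamma$ whenever $\rho$ is a weak limit, as $w\to\infty$, of configurations in which the origin is a positive $C$-island. Pass to a subsequence along which the indicators of the stable sets converge to some $f$. Its support $S$ is compact and nonempty, and $\av f\ge\tau$ on $S$.

Fix a small $\beta>0$. We will find a persistent profile that differs from $\rho$ only on a fixed bounded set, and by $O(\beta)$ in $L^1$. This suffices because $H$ is uniformly continuous.

\emph{Step 1: making the flips strict.} Let $\rho'=\rho+\beta(1-\rho)\one_\Sigma$, and let $U=\{\av{\bar\rho'}\ge1-\tau+\beta\tau/2\}$. The set $U$ is closed, and $\bar\rho'=1$ on $U$. We claim that, for large $w$, all flips of the closure lie in $wU$. Otherwise let $y_w$ be the first flip outside $wU$, and pass to a subsequence with $y_w/w\to y$. Then $\av{1-\bar\rho'}(y)\ge\tau(1-\beta/2)$. On $\Sigma$ we have $1-\bar\rho'\le(1-\beta)(1-\rho)\one_{U^c}$, and so
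\[
\av{(1-\rho)\one_{U^c}}(y)\ge\tau\,\frac{1-\beta/2}{1-\beta}>\tau .
\]
Since $U^c$ is open, $N(y_w)$ eventually contains more than $\tau m$ initially negative nodes outside $wU$. None of these flips before $y_w$, a contradiction. The claim implies $f\le\rho$ off $U$. Therefore $f\le\bar\rho'$ almost everywhere.

\emph{Step 2: making stability strict.} We construct a function $f'$ with $f\le f'\le1$ and $\|f'-f\|_1=O(\beta)$. It will vanish outside a compact set $S'\supseteq S$, and satisfy $\av{f'}>\tau$ on $S'$.

Let $f_1=f+\beta(1-f)\one_S$, and let $S_0$ be the compact set of $z\in S$ with $\av{(1-f)\one_S}(z)=0$. Then $\av{f_1}>\tau$ on $S\setminus S_0$. A density point of $S\cap\{f<1\}$ cannot lie in $S_0+B$, because a convex body has positive lower density at each of its points. So $f=1$ almost everywhere on $S\cap(S_0+B)$.

In the rest of this step, distances are Euclidean. Choose $h>0$ so that the closed $2h$-neighborhood $\Omega$ of $S_0+B$ satisfies $\int_{S\cap\Omega}(1-f)\le\beta$. Let $S'$ be the closed $r$-neighborhood of $S$. Take $0<r<h$ so small that $\vol(S'\setminus S)\le\beta$, and that $\av{f_1}>\tau$ within distance $r$ of the compact set $\{z\in S:\dist(z,S_0)\ge h\}$. Put $f'=1$ on $S'\cap\Omega$ and $f'=f_1$ elsewhere.

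It remains to check the points $z+v$ with $z\in S$, $\dist(z,S_0)<h$ and $\|v\|_2\le r$. For these, $z+v+B\subseteq\Omega$, so
\[
\av{f'}(z+v)=\av{\one_{S'-v}}(z)\ge\av{\one_S}(z)\ge\tau .
\]
Suppose that equality holds throughout, and let $O$ be the interior of $z+B$. Since $S$ is closed, every open subset of $O\cap(S'-v)$ lies in $S$. In particular, if $z'\in S\cap O$, then $S$ contains every point of $O$ at distance less than $r$ from $z'-v$. These points include $z'+t\xi$, provided that it lies in $O$, that $\xi\cdot v<0$, and that $t>0$ is small in terms of $\xi$ and $v$. If $v=0$, every direction $\xi$ is allowed. Starting from $z$ and iterating, we find that $S$ contains half of $O$. Thus $\av{\one_S}(z)\ge1/2>\tau$, a contradiction.

\emph{Step 3: combining the two.} Put $\rho''=\min\{1,\rho'+f'-f\}$, so that $\bar\rho''\ge\bar\rho'$. At each point, either $\bar\rho'=1$ or $\bar\rho'=\rho'$. Since $f\le\bar\rho'$, in both cases $\bar\rho''\ge f'$ almost everywhere. So $\rho''$ is persistent, with witness $S'$. \qed

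\section{Proof of Proposition~\ref{prop:values}}\label{app:values}

Let $\rho$ be persistent. If $\av\rho>1-\tau$ somewhere, Jensen's inequality gives $I(\rho)\ge H(1-\tau)$. Otherwise $\bar\rho=\rho$. Take $z\in S$ with maximal first coordinate. The average of $\rho$ over one half of $z+B$ exceeds $2\tau$, so $I(\rho)\ge H(2\tau)/2$. A profile equal to $1$ on a large ball is persistent, so $\gamma<\infty$.

Next let $\alpha<2^{-d-1}$. Choose $(2\alpha)^{1/d}<a<1/2$ and $\alpha<\alpha'<1/2$. Let $\rho=1/2+\alpha'$ on $(1+a)B$ and $\rho=1/2$ elsewhere. Then $\bar\rho=1$ on $aB$. Suppose that $\bar\rho=1$ on $bB$ for some $b\ge a$. For $z\in(b+1-2a)B$, the set $(z+B)\cap bB$ contains a translate of $aB$. Hence $\av{\bar\rho}(z)\ge1/2+a^d/2>1-\tau$, and $\bar\rho(z)=1$. It follows that $\bar\rho\equiv1$, so $\rho$ is persistent. Its cost is $(1+a)^dH(1/2+\alpha')$. Now let $a\downarrow(2\alpha)^{1/d}$ and $\alpha'\downarrow\alpha$.

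Finally let $d=2$, let $\lambda=\tau-1/4$ be small, and let $S$ be a disc of radius $1/\lambda$. Put $\rho=1/2+b\lambda$ on the part of $S$ within Euclidean distance $4$ of its boundary, and $\rho=1/2$ elsewhere. At points of $S$ within Euclidean distance $2$ of the boundary,
\[
\av{\rho\one_S}\ge(1/2+b\lambda)(1/2-O(\lambda))>\tau
\]
if $b$ is a large constant depending on $B$. At the other points of $S$, $\av{\rho\one_S}\ge1/2$. So $\rho$ is persistent, and $I(\rho)=O(\lambda^{-1}\lambda^2)=O(\lambda)$. \qed

\section{Proof of Theorem~\ref{thm:static}}\label{app:static}

Let $M$ be the set of initially negative nodes, and let $F\subseteq M$ be the set flipped by the positive closure in the whole torus. By domination and symmetry, it suffices to show that $\E|F|=o(n^d)$. Write $e(F,M\setminus F)$ for the number of pairs of neighbors between $F$ and $M\setminus F$, and put
\[
\xi(v)=\tfrac12(m-1)-|M\cap N(v)\setminus\{v\}| .
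\]
When a node flips, it has at most $(m-1)/4-1$ negative neighbors other than itself. Summing over the flips gives $e(F)+e(F,M\setminus F)\le((m-1)/4-1)|F|$. Also $\sum_{v\in F}|M\cap N(v)\setminus\{v\}|=2e(F)+e(F,M\setminus F)$. Therefore
\begin{equation}\label{eq:energy}
2|F|+e(F,M\setminus F)\le\sum_{v\in F}\xi(v).
\end{equation}
We show that the fluctuations of $\xi$ are almost everywhere too weak to satisfy \eqref{eq:energy}.

Choose powers of two $s_0\asymp w$, $s_1\asymp w^{3/2}$ and $s_2\asymp w^{9/4}$. Take $s_0$ so small that nodes in equal or adjacent cubes of side $s_0$ are neighbors. Tile all but a fraction $O(s_2/n)$ of the torus by $s_2$-cubes, and subdivide these into $s_1$-cubes and $s_0$-cubes. Call an $s_2$-cube $\Lambda$ \emph{good} if:
\begin{itemize}
\item at least a quarter of each of its $s_0$-cubes lies in $M$;
\item $|\xi|\le w^{d/2+0.1}$ on $\Lambda$;
\item $|\sum_{M\cap Q}\xi|\le w^{d+0.1}s^{d/2}$ for each of its cubes $Q$ of side $s\in\{s_1,s_2\}$.
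\end{itemize}
The last sum has mean zero. It depends on $O(s^d)$ spins, each of which changes it by $O(m)$. By the bounded differences inequality, $\Lambda$ is good with probability at least $1-e^{-w^{0.1}}$.

For such a cube $Q$ of side $s$ in a good $\Lambda$, put $f_Q=|F\cap Q|/|M\cap Q|$ and $e_Q=e(F\cap Q,(M\setminus F)\cap Q)$. We claim that
\begin{equation}\label{eq:poincare}
\sum_{v\in M\cap Q}|\one_F(v)-f_Q|=\frac{2|F\cap Q|\,|(M\setminus F)\cap Q|}{|M\cap Q|}=O(s/w^{d+1})\,e_Q .
\end{equation}
Join each node of $F\cap Q$ to each node of $(M\setminus F)\cap Q$ by a path of $s_0$-cubes that changes the coordinates in order. Pick a uniformly random node of $M$ in each intermediate cube. The resulting path uses a pair counted by $e_Q$. Each pair of neighbors is used by $O((s/w)^{d+1})$ paths in expectation. Since $|M\cap Q|\ge s^d/4$, this proves \eqref{eq:poincare}.

Let $Q$ range over the $s_1$-cubes of a good $\Lambda$. Then
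\[
\sum_{F\cap\Lambda}\xi=\sum_Q\sum_{M\cap Q}(\one_F-f_Q)\xi+\sum_Q(f_Q-f_\Lambda)\sum_{M\cap Q}\xi+f_\Lambda\sum_{M\cap\Lambda}\xi .
\]
By \eqref{eq:poincare}, the first term is $O(w^{0.6-d/2})e_\Lambda$. For the second, use $\sum_Q|f_Q-f_\Lambda||M\cap Q|\le\sum_{M\cap\Lambda}|\one_F-f_\Lambda|$ and \eqref{eq:poincare} to get $O(w^{1.35-3d/4})e_\Lambda$. The third term is $O(w^{0.1-d/8})|F\cap\Lambda|$. All three exponents are negative for $d\ge2$. So $\sum_{F\cap\Lambda}\xi\le e_\Lambda+|F\cap\Lambda|$ for large $w$.

Sum this over the good cubes, and use $\xi\le m$ elsewhere. By \eqref{eq:energy}, $|F|$ is at most $m$ times the number of nodes outside good cubes. Hence
\[
\E|F|/n^d\le m\big(e^{-w^{0.1}}+O(s_2/n)\big)=o(1).
\]
On $\Z^d$, a flip almost surely depends on finitely many earlier flips, so it occurs in the closure in some finite cube. Every finite cube embeds in a large torus, and the same conclusion follows. \qed

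\end{document}
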